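# Functoriality for the automorphic spectrum of classical symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a symmetric space of $GL(n)$, $Sp(2n)$ or split $SO(n)$ over a number field. We prove that every automorphic representation in the spectrum of the theta series of $X$, cuspidal or not, is a functorial lift through the dual group of $X$, as predicted by Sakellaridis and Venkatesh. The proof rests on a description of this spectrum that is valid for every symmetric space, and on the fact that its isolated points produce automorphic forms. For $GL(p+q)/GL(p)\times GL(q)$ we determine the spectrum exactly.

**Contents.** 1. Introduction. 2. The spectrum of theta series. 3. Classical groups.

## 1 Introduction

### 1.1 The prediction of Sakellaridis and Venkatesh

**1.1.1.** Fix a number field $F$ with adèle ring $\mathbb A$, a connected reductive $F$-group $G$, and an involution $\theta$ of $G$ defined over $F$. Let $H$ be an $F$-subgroup with $(G^\theta)^\circ\subset H\subset G^\theta$, and put $X=H\backslash G$. Each $\Phi\in C_c^\infty(X(\mathbb A))$ has a theta series
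$$K_\Phi(g)=\sum_{x\in X(F)}\Phi(xg).$$
Jacquet [Jac] asked which automorphic representations these series are built from. For cusp forms, this is a question about the non-vanishing of periods. But many spaces have no cuspidal spectrum at all.

Chaudouard [Cha2] studies one such space, $GL(2p+1)/GL(p+1)\times GL(p)$. He computes the part of $K_\Phi$ attached to the Levi subgroup $GL(2p)\times GL(1)$ and finds a discrete sum of Eisenstein series induced from symplectic cusp forms. He notes that this agrees with a general prediction, which we recall in §1.1.3. We prove that prediction for the whole spectrum of every symmetric space of a split classical group.

**1.1.2. The spectrum. —** In general $K_\Phi$ is not square integrable, so we locate its spectrum through its constant terms. Let $P=MN$ be a parabolic subgroup and $\sigma$ a cuspidal representation of $M(\mathbb A)$. The $\sigma$-components of the constant terms of the $K_\Phi$ are functions on the vector space $\mathfrak a_M$. Let $\Sigma_X(P,\sigma)\subset\mathfrak a^*_{M,\mathbb C}$ be the set of common zeros of the constant coefficient differential operators that kill all of them.

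An automorphic representation *appears in the spectrum of $X$* if it is a subquotient of an induced representation $I_P(\sigma_\lambda)$ with $\lambda\in\Sigma_X(P,\sigma)$. This notion is deliberately broad. It includes every constituent of every automorphic form that is a limit of theta series, or of their components along cuspidal data (Lemma 2.1.3.1). No unitarity is assumed.

**1.1.3. Dual groups. —** When $G$ is split, $X$ has a dual group $\widehat G_X$ with a homomorphism $\rho:\widehat G_X\times SL(2,\mathbb C)\to\widehat G$; see [SV], [KS], [Nad]. The Langlands parameters of the representations in the spectrum of $X$ are expected to factor through $\rho$ ([SV]; we follow the formulation in [Cha2, §1.1.3]).

The table describes $\rho$ for the classical groups. Here $p\ge q$, $W$ is the standard representation of $\widehat G_X$, and $S_b$ is the irreducible representation of $SL(2,\mathbb C)$ of dimension $b$, with $S_0=0$.

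| case | $G$ | $H^\circ$ over $\bar F$ | $\widehat G_X$ | $\mathrm{Std}\circ\rho$ |
|---|---|---|---|---|
| (A1) | $GL(2n)$ | $Sp(2n)$ | $GL(n)$ | $W\otimes S_2$ |
| (A2) | $GL(p+q)$ | $GL(p)\times GL(q)$ | $Sp(2q)$ | $W\oplus S_{p-q}$ |
| (B) | $SO(p+q)$, $p-q\geq2$ | $SO(p)\times SO(q)$ | $Sp(2q)$ if $p+q$ is odd, $SO(2q+1)$ otherwise | $W\oplus S_{p-q-1}$ |
| (C) | $Sp(2p+2q)$ | $Sp(2p)\times Sp(2q)$ | $Sp(2q)$ | $W\otimes S_2\oplus S_{2(p-q)+1}$ |
| (D) | $SO(2n)$ | $GL(n)$ | $Sp(2m)$, $m=\lfloor n/2\rfloor$ | $W\otimes S_2\oplus S_1^{\oplus(2n-4m)}$ |

The remaining pairs are $(GL(n),SO(n))$, $(Sp(2n),GL(n))$, and $(SO(p+q),SO(p)\times SO(q))$ with $p-q\le1$. For these, $\widehat G_X=\widehat G$ and $\rho$ is trivial on $SL(2,\mathbb C)$. In all cases let $G_X$ be the split $F$-group dual to $\widehat G_X$.

**1.1.4. Main result. —** Write $c(\pi_v)$ for the Satake class of an unramified representation, and $q_v$ for the size of the residue field at $v$.

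**Theorem 1.1.4.1.** — *Let $G$ be $GL(n)$, $Sp(2n)$ or split $SO(n)$, with $n\ge3$ in the last case. Let $X$ be any symmetric space of $G$ over $F$. If $\pi$ appears in the spectrum of $X$, there is an automorphic representation $\pi'$ of $G_X(\mathbb A)$ such that, for almost all $v$,*
$$c(\pi_v)\ \text{ is conjugate to }\ \rho\big(c(\pi'_v),\ \mathrm{diag}(q_v^{1/2},q_v^{-1/2})\big).$$
*For $G=SO(2n)$, conjugacy is taken under $O(2n,\mathbb C)$.*

The subgroup $H$ may be any $F$-form. For example, it may be a unitary group, or a restriction of scalars from a quadratic extension $E$. The proof applies in particular to every cuspidal representation with a non-zero $H$-period, whether or not it is generic.

**Remark 1.1.4.2.** — The theorem is not a formal consequence of its local counterpart. The adjoint lift of a non-dihedral cusp form on $GL(2)$ has the required Satake classes for $GL(3)/GL(2)\times GL(1)$ at almost all places, yet it is not a lift through $\rho$.

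**1.1.5. Earlier work. —** The analogous statement at a single unramified place goes back to Sakellaridis [Sak]. Boisseau [Boi] has recently refined it to a criterion for the distinction of unramified representations of Arthur type.

The global results we know concern individual pairs.

- For cusp forms on $GL(n)$, the theorem is due to Jacquet–Rallis [JR], Friedberg–Jacquet [FJ] and Pollack–Wan–Zydor [PWZ]. We use these results.
- For cusp forms in case (B), closely related statements come from the theta correspondence and the residue method [GJS], [PWZ].
- Beyond cusp forms, Offen [Off1] and Lapid–Offen [LO] treat case (A1) and the pair $(Sp(4n),Sp(2n)\times Sp(2n))$ in the $L^2$ setting.
- Outside the split setting, see [WX] for $(U(2n),Sp(2n))$, and [Cha1] for a complete expansion for $GL(n,E)/GL(n,F)$.

### 1.2 Isolated points and linear periods

**1.2.1.** The first step holds for every $(G,\theta)$. We show that $\Sigma_X(P,\sigma)$ lies in a finite union of explicit affine subspaces, one for each $P$-orbit in $X$ along which $\sigma$ has a non-zero period. Under a Hasse principle, each of these subspaces does lie in $\Sigma_X(P,\sigma)$ (Theorem 2.2.3.1). The unfolding we use is the one developed for pseudo-Eisenstein series in [LR], [Off1] and [LO].

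**1.2.2.** The second step extends to all symmetric spaces the discreteness observed in [Cha2].

**Theorem 1.2.2.1** (cf. Theorem 2.3.1.1). — *Let $\chi$ be a cuspidal datum for which the sets $\Sigma_X(P,\sigma)$ are finite. Then the $\chi$-component of $K_\Phi$ is an automorphic form for every $K$-finite $\Phi$.*

We use this as a tool. Given a cusp form with a non-zero period, we build a larger symmetric space in whose spectrum it gives an isolated point with negative exponent. The theta series of the larger space then produces a residual representation, and the shape of its Arthur parameter constrains the original cusp form. The enlargement is the one used in the residue method [JR], [PWZ]. Here it requires no truncation, no Eisenstein series and no genericity.

**1.2.3.** For linear periods we also prove a converse. Let $\Pi(\pi)$ be the cuspidal support of an automorphic representation $\pi$ of $GL(n,\mathbb A)$, viewed as a multiset. Call a multiset of cuspidal representations *symplectic* if it is stable under contragredient and contains each self-dual representation of orthogonal type an even number of times.

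**Theorem 1.2.3.1.** — *Let $X=GL(p)\times GL(q)\backslash GL(p+q)$ and $d=p-q\geq0$. Then $\pi$ appears in the spectrum of $X$ if and only if*
$$\Pi(\pi)=\Pi'\sqcup\{|\cdot|^{(d-1)/2},|\cdot|^{(d-3)/2},\dots,|\cdot|^{(1-d)/2}\}$$
*with $\Pi'$ symplectic, and at least one of the following holds:*

1. *$d>0$;*
2. *the character $|\cdot|^{1/2}$ belongs to $\Pi'$;*
3. *$L(1/2,\tau)\neq0$ for every self-dual $\tau$ of odd multiplicity in $\Pi'$.*

*If the cuspidal datum $\chi$ contains no such $\pi$, the term $J_\chi$ of the Guo–Jacquet trace formula of [CL] vanishes.*

**1.2.4. Scope. —** These results say which representations occur. They do not expand $K_\Phi$ as an integral of Eisenstein series, and they do not compute the non-zero $J_\chi$. Theorem 1.1.4.1 does not cover exceptional or non-split groups. For $Sp$ and $SO$ we use Arthur's classification [Art], and so share its dependencies (see [AGIKMS]).

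### 1.3 Organization of the article

**1.3.1.** Section 2 treats an arbitrary symmetric space. Section 3.1 collects the known results on classical groups that we need. Sections 3.2 and 3.3 determine the general linear factors of a distinguished cuspidal pair, and section 3.4 determines its classical factor. Theorems 1.1.4.1 and 1.2.3.1 are proved in sections 3.5 and 3.6.

## 2 The spectrum of theta series

### 2.1 Notation

**2.1.1.** For an $F$-group $Q$, put $[Q]=Q(F)\backslash Q(\mathbb A)$ and $\delta_Q=|\det\mathrm{Ad}|$. Adelic groups carry right Haar measures.

Fix a minimal parabolic subgroup $P_0$ of $G$, a maximal split torus $A_0\subset P_0$, and a good maximal compact subgroup $K\subset G(\mathbb A)$. Let $P=MN$ be a standard parabolic subgroup. We write $A_M$ for the split centre of $M$, and $H_M:M(\mathbb A)\to\mathfrak a_M$ for the Harish-Chandra map, with kernel $M(\mathbb A)^1$. Its usual central section is written $Y\mapsto e^Y$.

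The variety $X$ is affine, so it embeds equivariantly as a closed subvariety of a representation of $G$. Counting lattice points shows that $K_{|\Phi|}$ has moderate growth, with an exponent independent of $\Phi$. Hence $K_\Phi$ has uniform moderate growth.

**2.1.2. Cuspidal components. —** Let $\sigma$ be a cuspidal representation of $M(\mathbb A)$ that is trivial on $e^{\mathfrak a_M}$. Let $\mathcal A_\sigma$ be the space of smooth cusp forms of type $\sigma$, and put $\sigma_\lambda=\sigma\otimes e^{\langle\lambda,H_M\rangle}$.

Let $u$ be a function of uniform moderate growth on $[G]$, with constant term $u_P$. For $\varphi\in\mathcal A_\sigma$ and $g\in G(\mathbb A)$, set
$$u_{\varphi,g}(Y)=\delta_P(e^Y)^{-1/2}\int_{M(F)\backslash M(\mathbb A)^1}u_P(me^Yg)\,\overline{\varphi(m)}\,dm,\qquad Y\in\mathfrak a_M.$$
We use two standard facts.

- **(L1)** If all the $u_{\varphi,g}$ vanish, for all $(P,\sigma)$, then $u=0$ [MW, I.3].
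- **(L2)** For each cuspidal datum $\chi$ there is a $G(\mathbb A)$-equivariant projection $u\mapsto u_\chi$ on functions of uniform moderate growth. It preserves $u_{\varphi,g}$ when $(M,\sigma)\in\chi$ and kills it otherwise [BCZ, Theorem 2.9.4.1].

We write $K_{\Phi,\chi}$ for $(K_\Phi)_\chi$.

**2.1.3. The spectrum. —** A polynomial $D$ on $\mathfrak a_{M,\mathbb C}^*$ acts as a differential operator on $\mathfrak a_M$, with $De^{\langle\lambda,\cdot\rangle}=D(\lambda)e^{\langle\lambda,\cdot\rangle}$. Let $I_X(P,\sigma)$ be the ideal of those $D$ that kill every $(K_\Phi)_{\varphi,g}$. Let $\Sigma_X(P,\sigma)$ be its zero set.

By (L1), (L2) and the Nullstellensatz, $K_{\Phi,\chi}=0$ for all $\Phi$ if and only if $\Sigma_X(P,\sigma)$ is empty for all $(M,\sigma)\in\chi$.

**Lemma 2.1.3.1.** — *Let $u$ be an automorphic form. Suppose that $u$ is a limit of linear combinations of functions $K_\Phi$ and $K_{\Phi,\chi}$, weakly against Schwartz functions on $[G]$. Then the cuspidal exponents of $u$ of type $(P,\sigma)$ lie in $\Sigma_X(P,\sigma)$. Every irreducible subquotient of the representation generated by $u$ is a subquotient of $I_P(\sigma_\lambda)$ for one of these exponents $\lambda$.*

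**Proof.** — Let $D\in I_X(P,\sigma)$. The integral of $Du_{\varphi,g}(Y)$ against test functions in $Y$ and $g$ is the pairing of $u$ with a pseudo-Eisenstein series, which is a Schwartz function. Passing to the limit gives $Du_{\varphi,g}=0$. Since $u_{\varphi,g}$ is an exponential polynomial, $D$ vanishes at each of its exponents.

By (L1), the cuspidal components embed the representation generated by $u$ in a finite sum of induced representations. Each of these has a finite filtration whose quotients are of the form $I_P(\sigma_\lambda)$, with $\lambda$ an exponent of $u$. □

### 2.2 Parabolic orbits

**2.2.1. Admissible points. —** Write $x\in X(F)$ as $Hg$ with $g\in G(\bar F)$. The involution $\theta_x=\mathrm{Int}(g)^{-1}\circ\theta\circ\mathrm{Int}(g)$ is defined over $F$. The stabilizer $G_x$ of $x$ is open in $G^{\theta_x}$. For $Q\subset G$, put $Q_x=Q\cap G_x$.

Call $x$ *admissible* for $M$ if $\theta_x(M)=M$. In that case $P_x=M_xN_x$, the group $M_x$ is reductive, and $\mathfrak a_M=\mathfrak a^+\oplus\mathfrak a^-$ splits into eigenspaces of $\theta_x$. Define a character of $M_x(\mathbb A)$ by
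$$\delta_x=\delta_{P_x}\,\delta_P^{-1/2}.$$
If a root $\alpha$ of $A_M$ is fixed by $\theta_x$, let $\mathfrak g_\alpha^\pm$ be the eigenspaces of $\theta_x$ in its root space.

**Lemma 2.2.1.1.** — *For $m\in M_x(\mathbb A)$,*
$$\delta_x(m)^2=\prod_{\alpha>0,\ \theta_x\alpha=\alpha}\frac{|\det(m\,|\,\mathfrak g_\alpha^+)|}{|\det(m\,|\,\mathfrak g_\alpha^-)|}.$$
*The same formula holds over a completion of $F$.*

**Proof.** — We have $\delta_x^2=|\det(\cdot\,|\,\mathfrak n_x)|^2\,|\det(\cdot\,|\,\mathfrak n)|^{-1}$. The map $\theta_x$ identifies $\mathfrak g_\alpha$ with $\mathfrak g_{\theta_x\alpha}$ as $M_x$-modules.

A pair of distinct positive roots $\alpha,\theta_x\alpha$ contributes one copy of $\mathfrak g_\alpha$ to $\mathfrak n_x$ and two copies to $\mathfrak n$. These contributions cancel.

The positive roots with $\theta_x\alpha<0$ contribute nothing to $\mathfrak n_x$. They are permuted by $\alpha\mapsto-\theta_x\alpha$, so the sum of their root spaces is a self-dual $M_x$-module. Its determinant has modulus $1$.

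Only the fixed roots remain, and they give the stated product. □

**2.2.2. Distinguished representations. —** Let $x$ be admissible and $A_x=e^{\mathfrak a^+}$. A cuspidal representation $\pi$ of $M(\mathbb A)$, not necessarily unitary, is *$x$-distinguished* if two conditions hold. First, its central character equals $\delta_x$ on $A_x$. Second,
$$\int_{A_xM_x(F)\backslash M_x(\mathbb A)}\phi(m)\,\delta_x(m)^{-1}\,dm\neq0$$
for some cusp form $\phi$ of type $\pi$. The integral converges because cusp forms are rapidly decreasing. If it is non-zero, then by Fubini the analogous integral for $M_x^\circ$ is non-zero on some translate of $\phi$.

Define $\rho_x\in(\mathfrak a^+)^*$ by $\delta_x(e^Y)=e^{\langle\rho_x,Y\rangle}$. For $\varphi\in\mathcal A_\sigma$, put
$$\mathcal P_x(\varphi)=\int_{M_x(F)\backslash (M_x(\mathbb A)\cap M(\mathbb A)^1)}\overline{\varphi(m)}\,\delta_x(m)^{-1}dm,\qquad \Lambda_x=\{\lambda\in\mathfrak a^*_{M,\mathbb C}:\lambda|_{\mathfrak a^+}=-\rho_x\}.$$
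Then the contragredient $\sigma_\lambda^\vee$ is $x$-distinguished if and only if $\lambda\in\Lambda_x$ and $\mathcal P_x\ne0$ on $\mathcal A_\sigma$.

There are only finitely many distinct subspaces $\Lambda_x$. Indeed, the normalizer of $A_M$ is finite modulo its centralizer, so there are finitely many possibilities for $\theta_x|_{\mathfrak a_M}$. Moreover $\rho_x$ is determined by this restriction and by the dimensions of the $\mathfrak g_\alpha^\pm$.

**2.2.3. Description of the spectrum. —** Write $\ker^1(F,\cdot)$ for the set of everywhere locally trivial classes in $H^1(F,\cdot)$.

**Theorem 2.2.3.1.** —

1. *If $\lambda\in\Sigma_X(P,\sigma)$, then $\sigma_\lambda^\vee$ is $x$-distinguished for some admissible $x\in X(F)$.*
2. *If $\sigma_\lambda^\vee$ is $x$-distinguished and $\ker^1(F,M_x)$ is trivial, then $\lambda\in\Sigma_X(P,\sigma)$.*

**2.2.4. Proof of Theorem 2.2.3.1. —** After translating $\Phi$, we need only consider $g=1$. Fix $\varphi\in\mathcal A_\sigma$ and $\beta\in C_c^\infty(\mathfrak a_M)$. Define a function on $P(\mathbb A)$ by
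$$f(nm)=\overline{\varphi(m)}\,\beta(H_M(m))\,\delta_P(m)^{-1/2}.$$
It is rapidly decreasing on $[M]$, so the following unfolding converges absolutely:
$$\int_{\mathfrak a_M}(K_\Phi)_{\varphi,1}\,\beta=\int_{[P]}K_\Phi f=\sum_{x\in X(F)/P(F)}\ \int_{P_x(\mathbb A)\backslash P(\mathbb A)}\Phi(xp)\,I_x(p)\,dp,\tag{2.2.4.1}$$
where
$$I_x(p)=\int_{[P_x]}f(yp)\,\delta_P(y)\,\delta_{P_x}(y)^{-1}dy.$$
By [HW, Lemma 2.4], $P_0$ contains a $\theta_x$-stable maximal split torus. So we may choose each representative $x$ such that $\theta_x(A_0)=A_0$.

*Non-admissible orbits.* Suppose $\theta_x(M)\ne M$. Then $M\cap\theta_x(N)$ is the unipotent radical of the proper parabolic subgroup $M\cap\theta_x(P)$ of $M$.

Let $U$ be the unipotent radical of $P\cap\theta_x(P)$. The group $U^{\theta_x}$ is connected and normal in $P_x$. Its projection to $M$ is all of $M\cap\theta_x(N)$: if $Z\in\mathfrak m\cap\theta_x(\mathfrak n)$, then $Z+\theta_xZ$ lies in its Lie algebra and projects to $Z$.

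Integrating first over $[U^{\theta_x}]$ therefore produces a constant term of $\overline\varphi$. Hence $I_x=0$.

*Admissible orbits.* Let $p=nm$ and $Y=H_M(m)$, and let $R$ denote right translation. Then
$$I_x(p)=\delta_P(m)^{-1/2}\ \mathcal P_x(R(m)\varphi)\int_{\mathfrak a^+}\beta(Y'+Y)\,e^{-\langle\rho_x,Y'\rangle}dY'.\tag{2.2.4.2}$$
Let $T_x$ be the distribution on $\mathfrak a^+\oplus\mathfrak a^-$ given by $e^{-\rho_x}$ on the first factor and the Dirac mass at $0$ on the second. The last integral is the pairing of $\beta$ with a translate of $T_x$. Note that $DT_x=0$ if and only if $D$ vanishes on $\Lambda_x$.

*Proof of 1.* Let $Z$ be the union of the $\Lambda_x$ for which $\mathcal P_x\neq0$ on $\mathcal A_\sigma$. Suppose $D$ vanishes on $Z$, and take $\beta=D^t\beta_0$, where $D^t$ is the transpose of $D$. Then every $I_x$ vanishes, so $D\in I_X(P,\sigma)$. Since $Z$ is Zariski closed, $\Sigma_X(P,\sigma)\subset Z$.

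*Proof of 2.* Let $D\in I_X(P,\sigma)$ and $\beta=D^t\beta_0$. Choose $\varphi$ with $\mathcal P_x(\varphi)\ne0$.

The map $\Phi\mapsto\int_{[P]}K_\Phi f$ is a Radon measure on $X(\mathbb A)$. It vanishes on $C_c^\infty(X(\mathbb A))$, so it is zero. Hence the right side of (2.2.4.1) vanishes for every bounded Borel function $\Phi$ with compact support.

Now $\ker^1(F,P_x)$ is trivial, because $\ker^1(F,M_x)$ is trivial and $N_x$ is unipotent. Therefore $X(F)\cap xP(\mathbb A)=xP(F)$. So the adelic orbit $xP(\mathbb A)$ is disjoint from those of the other representatives.

Take for $\Phi$ the indicator function of the image in $X(\mathbb A)$ of a compact subset of $P_x(\mathbb A)\backslash P(\mathbb A)$. Only the term indexed by $x$ survives. Thus the continuous density $I_x$ has integral zero on every compact set, and $I_x(1)=0$.

By (2.2.4.2), $\langle DT_x,\beta_0\rangle=0$ for every $\beta_0$. So $D$ vanishes on $\Lambda_x$, and $\Lambda_x\subset\Sigma_X(P,\sigma)$. □

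### 2.3 Isolated points

**2.3.1.** The following statement makes Theorem 1.2.2.1 precise and gives a criterion for square integrability.

**Theorem 2.3.1.1.** — *Let $\chi$ be a cuspidal datum such that $\Sigma_X(P,\sigma)$ is finite for every $(M,\sigma)\in\chi$.*

1. *If $\Phi$ is $K$-finite, then $K_{\Phi,\chi}$ is an automorphic form.*
2. *Suppose that $G$ is semisimple and that these sets are not all empty. Suppose also that the real part of each of their points is a combination of the simple roots of $P$ with strictly negative coefficients. Then the discrete spectrum of $G$ contains a subquotient of $I_P(\sigma_\lambda)$, for some $(M,\sigma)\in\chi$ and $\lambda\in\Sigma_X(P,\sigma)$.*

**Proof.** — Let $\mathfrak z$ be the centre of the enveloping algebra of $G$. The Harish-Chandra homomorphism for $M$, followed by the infinitesimal character of $\sigma$ on $M(\mathbb A)^1$, gives an algebra homomorphism $z\mapsto D_{z,\sigma}$ such that
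$$(zu)_{\varphi,g}=D_{z,\sigma}\,u_{\varphi,g}.$$

The datum $\chi$ contains finitely many standard pairs, and each ideal $I_X(P,\sigma)$ has finite codimension. So the elements $z$ with $D_{z,\sigma}\in I_X(P,\sigma)$ for all these pairs form an ideal of finite codimension in $\mathfrak z$. By (L1) and (L2), this ideal kills $K_{\Phi,\chi}$. This proves 1.

In case 2, some $K_{\Phi,\chi}$ is non-zero. After projecting to a $K$-type, we may assume that $\Phi$ is $K$-finite. By Lemma 2.1.3.1 and Langlands' criterion [MW, I.4.11], this automorphic form is square integrable. Any irreducible summand of the representation it generates has the required form. □

## 3 Classical groups

### 3.1 Parameters

**3.1.1.** Let $\mathcal R$ be the free abelian group on the cuspidal representations, unitary or not, of the groups $GL(m,\mathbb A)$ for $m\geq1$. Write $\Pi\geq\Pi'$ if $\Pi-\Pi'$ is effective.

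Twisting by $|\det|^{1/2}$ is an operator $\nu$ on $\mathcal R$. Put
$$[b]=\nu^{b-1}+\nu^{b-3}+\dots+\nu^{1-b},\qquad[0]=0,\qquad\langle a\rangle=\nu^a+\nu^{-a}.$$
We identify a Laurent polynomial in $\nu$ with its value on the trivial character $\mathbf 1$ of $GL(1,\mathbb A)$.

An element of $\mathcal R$ is *symplectic* if it is effective and self-dual, and every self-dual cuspidal representation of orthogonal type has even multiplicity in it. *Orthogonal* elements are defined by exchanging the two types.

For almost all $v$, the Satake eigenvalues of $\Pi\in\mathcal R$ define an element $c_v(\Pi)$ of the group ring $\mathbb Z[\mathbb C^\times]$. We use two results of Jacquet and Shalika [JS1].

- **(JS1)** If $c_v(\Pi)=0$ for almost all $v$, then $\Pi=0$.
- **(JS2)** The Satake eigenvalues $z$ of a unitary cuspidal representation satisfy $q_v^{-1/2}<|z|<q_v^{1/2}$.

**3.1.2.** Let $G(V)$ be $Sp(V)$ or split $SO(V)$, and assume it is semisimple. By Arthur [Art, Theorems 1.5.2 and 1.5.3], every $\pi$ in the discrete spectrum has a parameter
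$$\Pi(\pi)=\sum_i[b_i]\,\tau_i.\tag{3.1.2.1}$$
Here each $\tau_i$ is a self-dual cuspidal representation. It has the type of $\widehat G$ when $b_i$ is odd, and the opposite type when $b_i$ is even. For almost all $v$, $c_v(\Pi(\pi))$ lists the eigenvalues of $c(\pi_v)$ in the standard representation.

For the trivial groups, put $\Pi=\mathbf 1$ for $Sp(0)$, and $\Pi=0$ for $SO(0)$ and $SO(1)$.

By [Lan], every automorphic representation $\pi$ is a subquotient of some $I_P(\pi_1\otimes\dots\otimes\pi_\ell\otimes\pi_0)$. Here $\pi_1,\dots,\pi_\ell$ are cuspidal on general linear groups, and $\pi_0$ is cuspidal on a smaller group $G(V_0)$. Put
$$\Pi(\pi)=\Pi_{\rm lin}+\Pi(\pi_0),\qquad\Pi_{\rm lin}=\sum_{i\ge1}(\pi_i+\pi_i^\vee).$$
This element has the type of $\widehat G$ and trivial determinant. For $G=GL(V)$ there is no factor $\pi_0$, and we put $\Pi(\pi)=\Pi_{\rm lin}=\sum\pi_i$.

**Lemma 3.1.2.2.** — *Every symplectic $\Pi'$ of degree $2m$ is the parameter of an automorphic representation of split $SO(2m+1)$. Every orthogonal $\Pi'$ of degree $2m+1$ and trivial determinant is the parameter of an automorphic representation of $Sp(2m)$.*

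**Proof.** — Write $\Pi'=\sum\tau_i+\sum(\kappa_j+\kappa_j^\vee)$, where the $\tau_i$ are the distinct self-dual members of odd multiplicity. The $\tau_i$ all have the type of $\Pi'$. By automorphic descent [GRS], $\sum\tau_i$ is the parameter of a cuspidal representation of a group in the same series. Induce this representation together with the $\kappa_j$, and take an irreducible subquotient. □

**3.1.3. Known periods of cusp forms. —** We use the following results.

- **(P1)** Cusp forms on $GL(2a)$ have zero period over $Sp(2a)$ [JR].
- **(P2)** If $a\ne b$ and $a+b\geq2$, cusp forms on $GL(a+b)$ have zero period over $GL(a)\times GL(b)$. This holds against any product of powers of $|\det|$ on the two factors [FJ, Proposition 2.1].
- **(P3)** Let $\tau$ be a unitary cuspidal representation of $GL(2a)$. It has a non-zero period over $GL(a)\times GL(a)$ against $|\det g_+/\det g_-|^t$ if and only if $\tau$ is symplectic and $L(1/2+t,\tau)\neq0$ ([FJ, Proposition 2.3 and Theorem 4.1], [JS2]). Here $L$ is the completed $L$-function. It does not vanish for real $t$ with $|t|\geq1/2$ [JS0].
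- **(P4)** Let $E/F$ be a quadratic extension. A unitary cuspidal representation of $GL(2a)$ with a non-zero period over $GL(a,E)$ is symplectic [PWZ, §1.1.4].
- **(P5)** If $V=V^+\oplus V^-$ is a non-zero symplectic space, cusp forms on $Sp(V)$ have zero period over $Sp(V^+)\times Sp(V^-)$ [AGR].

When a block or a summand is zero, (P2) and (P5) express the orthogonality of cusp forms to characters.

### 3.2 Involutions

**3.2.1.** In this section the base field $k$ is $F$ or a completion of $F$.

An involution of $GL(V)$ is either inner or the inverse of the adjoint for a symmetric or alternating form. An involution of $Sp(V)$ or $SO(V)$ is conjugation by a similitude. Whenever $\theta=\mathrm{Int}(J)$, the element $J^2=\gamma$ is a scalar. If $J$ is a similitude, its adjoint satisfies $J^*=\pm J$.

The five cases of §1.1.3 are therefore as follows.

- **(A1)** $G=GL(V)$, and $\theta$ comes from an alternating form.
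- **(A2)** $G=GL(V)$ and $\theta=\mathrm{Int}(J)$.
- **(B)** $G=SO(V)$ and $J^*=J$.
- **(C)** $G=Sp(V)$ and $J^*=J$.
- **(D)** $G=SO(V)$ and $J^*=-J$.

If $\gamma$ is a square in $k$, we rescale $J$ so that $\gamma=1$. The *trace* of a $J$-stable subspace means the trace of $\bar J=J/\sqrt\gamma$ on it. It is zero if $\gamma$ is not a square.

Let $d$ be the trace of $V$, and choose the sign of $J$ so that $d\geq0$. Then $d=p-q$ in cases (A2) and (B), $d=2(p-q)$ in case (C), and $d=0$ in case (D). Replacing $\theta$ by $\theta_x$ changes neither the case nor $d$.

**3.2.2. Blocks. —** Decompose $V$ into weight spaces for $A_M$.

- If $G=GL(V)$, then $V=V_1\oplus\dots\oplus V_\ell$. The positive roots are $e_i-e_j$ for $i<j$.
- Otherwise $V=V_0\oplus\bigoplus_{i=1}^\ell(V_i\oplus V_{-i})$ and $M=\prod GL(V_i)\times G(V_0)$. The positive roots are among $e_i\pm e_j$ for $i<j$, $e_i$ and $2e_i$. In the orthogonal case $\dim V_0\neq2$.

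Put $n_i=\dim V_i$.

Let $x$ be admissible, and let $J$, or the alternating form in case (A1), now define $\theta_x$. Then $J$ permutes the weight spaces and preserves $V_0$. In case (A1), the form puts each $V_i$ in duality with a single $V_j$.

The indices $i\geq1$ are of three kinds, and $M_x^\circ$ is the direct product of the following factors.

- *Fixed index:* $JV_i=V_i$. The factor is the centralizer of $J$ in $GL(V_i)$. It equals $GL(V_i^+)\times GL(V_i^-)$ if $\gamma=1$, and $GL(n_i/2,k(\sqrt\gamma))$ otherwise.
- *Self-paired index:* $JV_i=V_{-i}$, or in case (A1) the form is non-degenerate on $V_i$. The factor is the connected isometry group of the resulting bilinear form on $V_i$. This form is symmetric in case (B), and alternating in cases (A1), (C) and (D).
- *Pair of indices* $\{i,j\}$: all remaining indices. The factor is one copy of $GL(V_i)$. It embeds in $GL(V_i)\times GL(V_j)$ as $g\mapsto(g,g)$ or $g\mapsto(g,{}^tg^{-1})$. The first embedding occurs in case (A2), the second in case (A1), and both may occur in the other cases.

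Outside type A there is also the factor $H_0$, the connected centralizer of $J$ in $G(V_0)$.

Let $d_i$ be the trace of $V_i$ if $i$ is fixed, and put $d_i=0$ otherwise. Let $d_0$ be the trace of $V_0$. Then $d=\sum_{i\ge1}d_i$ in case (A2), and $d=d_0+2\sum_{i\geq1}d_i$ in cases (B) and (C). In case (D), $d_0=0$.

**3.2.3. The character $\delta_x$. —** In the sums below, $j$ ranges over indices $\geq1$.

**Lemma 3.2.3.1.** —

1. *On the factor attached to a pair, $\delta_x$ is trivial in case (A2). It equals $|\det|^{\pm1}$ in the other cases.*

2. *For a fixed index $i$ and a scalar $z\in GL(V_i)$, we have $\delta_x(z)=|z|^{n_ia_i/2}$, where*
$$n_ia_i=\begin{cases}d_is_i,\quad\text{with } s_i=\sum_{j>i}d_j-\sum_{j<i}d_j,&\text{(A2)}\\[2pt] d_i\big(d_0+d_i+2\sum_{j>i}d_j\big)-n_i,&\text{(B)}\\[2pt] d_i\big(d_0+d_i+2\sum_{j>i}d_j\big)+n_i,&\text{(C)}\\[2pt] n_i-d_i\big(d_i+2\sum_{j<i}d_j\big).&\text{(D)}\end{cases}$$
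*In case (A2) with $\gamma=1$, more precisely, $\delta_x(g_+,g_-)=|\det g_+/\det g_-|^{s_i/2}$.*

3. *The character $\delta_x$ is trivial on $H_0$, except in case (D) with $\gamma=1$. In that case $H_0=GL(V_0^+)$, and $\delta_x$ is a real power of $|\det|$.*

**Proof.** — We apply Lemma 2.2.1.1.

*Assertion 1.* In case (A2), the factor acts trivially on every $\theta_x$-fixed root space. In the other cases it acts non-trivially on exactly one positive fixed root space. That space is isomorphic to $V_i\otimes V_i$ or its dual, and $\theta_x$ acts on it by the flip, up to sign. The determinants of $g$ on $\mathrm{Sym}^2V_i$ and $\wedge^2V_i$ have ratio $(\det g)^2$. This gives 1.

*Assertion 2.* In case (A2), the root $\pm(e_i-e_j)$ with $j$ fixed contributes $|\det g_+/\det g_-|^{\pm d_j}$ to $\delta_x^2$, the sign being $+$ for $j>i$. If $\gamma$ is not a square, all the $d_j$ vanish.

In the other cases, $\mathfrak g$ is $\wedge^2V$ or $\mathrm{Sym}^2V$. The involution acts by $\bar J\otimes\bar J$ in cases (B) and (C), and by $-\bar J\otimes\bar J$ in case (D). The trace of $V_{-i}$ is $d_i$ in cases (B) and (C), and $-d_i$ in case (D). For fixed indices $i<j$, the traces of $\theta_x$ on the root spaces are therefore:

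| | $e_i-e_j$ | $e_i+e_j$ | $e_i$ | $2e_i$ |
|---|---|---|---|---|
| (B) | $d_id_j$ | $d_id_j$ | $d_id_0$ | $(d_i^2-n_i)/2$ |
| (C) | $d_id_j$ | $d_id_j$ | $d_id_0$ | $(d_i^2+n_i)/2$ |
| (D) | $d_id_j$ | $-d_id_j$ | $0$ | $(n_i-d_i^2)/2$ |

The number $n_ia_i$ is the sum of these traces over the positive fixed roots, each weighted by the coefficient of $e_i$ in the root. This gives 2.

*Assertion 3.* The group $H_0$ acts non-trivially only on the root spaces $V_i\otimes V_0$. In cases (B) and (C) it has determinant $1$ on each eigenspace of $J$ in $V_0$. In case (D) with $\gamma$ not a square, it is a unitary group and has no non-trivial $k$-rational character. The remaining case is clear. □

### 3.3 The linear factors

**3.3.1.** Let $k=F$. Let $\pi_1\otimes\dots\otimes\pi_\ell$, tensored with $\pi_0$ outside type A, be an $x$-distinguished cuspidal representation of $M(\mathbb A)$.

**Proposition 3.3.1.1.** — *The element $\Pi_{\rm lin}$ has the following form.*

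- *(A1) $\Pi_{\rm lin}=[2]\Pi'$, with $\Pi'$ effective.*
- *(A2) $\Pi_{\rm lin}=\Pi'+[d]$, with $\Pi'$ symplectic.*
- *(B) $\Pi_{\rm lin}\geq\sum\langle h\rangle$, summed over the integers $h\equiv d\pmod 2$ with $d_0\le h\le d-2$.*
- *(C) If $d_0=0$, then $\Pi_{\rm lin}+\mathbf 1=[2]\Pi'+[d+1]$, with $\Pi'$ symplectic.*
- *(D) $\Pi_{\rm lin}=[2]\Pi'+\epsilon\langle0\rangle$, with $\Pi'$ symplectic. Here $\epsilon\in\{0,1\}$ is the parity of $\sum_{i\geq1}n_i$.*

**Proof.** — The period against $\delta_x^{-1}$ is non-zero on each factor of $M_x^\circ$. By (P1), there are no self-paired indices outside case (B).

For a pair, the period is a Petersson pairing. By Lemma 3.2.3.1(1), the contribution of the pair to $\Pi_{\rm lin}$ is, for some cuspidal $\kappa$:

- $[2]\kappa$ in case (A1);
- $\kappa+\kappa^\vee$ in case (A2);
- $[2](\kappa+\kappa^\vee)$ in cases (C) and (D).

This settles case (A1).

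Let $i$ be fixed with $d_i=0$. By (P3) or (P4), $\pi_i=\nu^{a_i}\tau_i$ with $\tau_i$ symplectic. In case (A2), $a_i=0$ and the contribution is $\tau_i$. In cases (C) and (D), $a_i=1$ and the contribution is $[2]\tau_i$.

Let $i$ be fixed with $d_i\neq0$. By (P2), $n_i=1$. Hence $d_i=\pm1$ and $\pi_i=\nu^{a_i}$. Call such an index a *step*. It remains to add up the contributions of the steps, which we arrange into a path.

*Case (A2).* Read the steps by increasing $i$, as the moves $h\mapsto h+d_i$ of a path from $0$ to $d$. A step across the edge $\{h,h+1\}$ contributes $\nu^{d-1-2h}$ if it goes up, and the inverse if it goes down.

Each edge with $0\le h<d$ is crossed upwards once more than downwards. These extra crossings add up to $[d]$. All other crossings pair off into terms $\langle a\rangle$, which are symplectic.

*Cases (B) and (C).* Read the steps by decreasing $i$, as the moves $h\mapsto h+2d_i$ of a path from $d_0$ to $d$.

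In case (B), a step starting at $h$ has $a_i=d_ih$, so it contributes $\langle h\rangle$. The path has a step starting at each $h\equiv d\pmod 2$ with $d_0\le h\le d-2$. This proves (B).

In case (C), a step ending at $h'$ has $a_i=d_ih'$, so it contributes $\langle h'\rangle$. Two opposite crossings of the edge $\{h,h+2\}$ contribute
$$\langle h\rangle+\langle h+2\rangle=[2]\langle h+1\rangle.$$
If $d_0=0$, the unpaired crossings contribute $\langle2\rangle+\langle4\rangle+\dots+\langle d\rangle=[d+1]-\mathbf 1$. This proves (C).

*Case (D).* Read the steps by increasing $i$, as the moves $h\mapsto h+d_i$ of a path starting at $0$. A step starting at $h$ has $a_i=-2d_ih$, so it contributes $\langle2h\rangle$. Two consecutive steps contribute
$$\langle2h\rangle+\langle2h\pm2\rangle=[2]\langle2h\pm1\rangle.$$
The number of steps has parity $\epsilon$, since all other indices contribute an even amount to $\sum n_i$. If this number is odd, set aside the first step, which contributes $\langle0\rangle$. Then group the remaining steps consecutively in twos. □

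**3.3.2. Local variant. —** Let $k=F_v$ be non-archimedean, and let $P$ be a Borel subgroup in case (C) or (D). Then $V_0=0$ and all $n_i=1$. Let $\xi=\otimes\,\xi_i$ be an unramified character of $M(F_v)$ that equals $\delta_x$ on $M_x(F_v)$.

A line carries no non-degenerate alternating form, so there are only pairs and steps. The computation above then applies to the characters $\xi_i$ without change. It gives the identities (C) and (D) in $\mathbb Z[\mathbb C^\times]$, for some element $\Pi'$ of that ring. Here $\nu$ stands for the basis element $q_v^{-1/2}$.

### 3.4 The cuspidal case

**3.4.1. Case (B). —** This is where we use isolated points.

**Proposition 3.4.1.1.** — *Let $V_0$ be a split quadratic space of dimension at least $3$, and let $\pi_0$ be a cuspidal representation of $SO(V_0)$. Suppose that $\pi_0$ has a non-zero period over $SO(V_0^+)\times SO(V_0^-)$, for an orthogonal decomposition with $d_0=\dim V_0^+-\dim V_0^-\geq2$. Then $\Pi(\pi_0)\geq[d_0-1]$.*

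**Proof.** — Among the orthogonal decompositions $V_0=W^+\oplus W^-$ for which $\pi_0$ has a non-zero period, choose one with $r=\dim W^+-\dim W^-$ maximal. Then $r\geq d_0$ and $r\equiv d_0\pmod2$. Conjugating $\pi_0$ by an element of $O(V_0)(F)$ changes neither $r$ nor $\Pi(\pi_0)$.

*A larger space.* Add a hyperbolic plane: $V=V_1\oplus V_0\oplus V_{-1}$. Put
$$G=SO(V),\qquad H=SO(V_1\oplus W^+\oplus V_{-1})\times SO(W^-),\qquad X=H\backslash G.$$
The corresponding involution has trace $r+2$.

Let $P$ be the stabilizer of $V_1$, so that $M=GL(1)\times SO(V_0)$. Let $\chi$ be the class of $(M,\mathbf 1\otimes\pi_0^\vee)$. Its standard representatives all have Levi subgroup $M$. They are obtained by replacing $\pi_0$ with its conjugates under $O(V_0)(F)$.

*The spectrum is a single point.* For an admissible $x$, the trace of $V_0$ is $r+2-2d_1$, with $d_1\in\{1,0,-1\}$. By the maximality of $r$, only $d_1=1$ can give a distinguished representation.

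In that case $\mathfrak a^-=0$, and $a_1=r$ by Lemma 3.2.3.1. So by Theorem 2.2.3.1(1), the sets $\Sigma_X(P,\sigma)$ for $(M,\sigma)\in\chi$ contain at most the point $\lambda=-\frac r2e_1$.

At the base point, $M_x=GL(1)\times SO(W^+)\times SO(W^-)$. The set $\ker^1(F,M_x)$ is trivial, by Hilbert 90 and the Hasse–Minkowski theorem. By Theorem 2.2.3.1(2), the point $\lambda$ does occur.

*Conclusion.* Since $r>0$, Theorem 2.3.1.1 gives a representation $\pi$ in the discrete spectrum of $SO(V)$ with
$$\Pi(\pi)=\Pi(\pi_0)+\langle r\rangle.$$
This element contains $\nu^r$. So its expression (3.1.2.1) has a term $[b]\,\mathbf 1$ with $b\geq r+1$ and $b\equiv r+1\pmod2$. Therefore
$$\Pi(\pi_0)\geq[r+1]-\langle r\rangle=[r-1]\geq[d_0-1].\qquad□$$

**3.4.2. Cases (C) and (D). —** Put $\varepsilon=1$ in case (C) and $\varepsilon=0$ in case (D).

**Proposition 3.4.2.1.** — *Let $\pi_0$ be a cuspidal representation of $G(V_0)$. Suppose it has a non-zero period over $H_0$ against a character as in Lemma 3.2.3.1(3). Then $d_0=0$ and*
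$$\Pi(\pi_0)=[2]\Pi_0'+\varepsilon\mathbf 1,\qquad\text{with }\Pi_0'\text{ symplectic}.$$
*In case (D), $n_0=\frac12\dim V_0$ is even.*

**Proof.** — We may assume $V_0\neq0$. In case (C), (P5) shows that $\gamma$ is not a square in $F$. So $d_0=0$ in both cases.

*Step 1: local divisibility.* We show that $n_0$ is even in case (D), and that for almost all $v$,
$$c_v\big(\Pi(\pi_0)-\varepsilon\mathbf 1\big)\in[2]\,\mathbb Z[\mathbb C^\times].\tag{3.4.2.2}$$

Suppose the period is non-zero against $\omega^{-1}$. For almost all $v$, the representation $\pi_{0,v}$ is a quotient of an unramified principal series $I(\xi)$. Hence $I(\xi)$ carries a non-zero $(H_0(F_v),\omega)$-equivariant linear form.

Filter $I(\xi)$ by the finitely many $H_0(F_v)$-orbits on the flag variety, and apply Frobenius reciprocity (see [Off2]). This gives an orbit whose representative $x$ is admissible for the split torus $M$, such that $\xi=\delta_x\omega$ on $M_x(F_v)$. Here $\omega$ is transported to the stabilizer of $x$.

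Suppose first that $\gamma$ is not a square in $F$. Then $\omega=1$, and §3.3.2 applies with $d=0$. In case (C) this gives (3.4.2.2) at once. In case (D), take a place where $\gamma$ is not a square. There no line is $J$-stable, so all indices belong to pairs and $n_0$ is even. Then §3.3.2 gives (3.4.2.2) at almost all places.

There remains case (D) with $\gamma=1$, where $H_0=GL(V_0^+)$. For a given cusp form, the period against $|\det|^{-t}$ is an entire function of $t$. For some cusp form it is not identically zero. So we may choose a real $t$ at which it is non-zero, and such that no number $q_v^{\pm t+m/2}$ with $m\in\mathbb Z$ is a Satake eigenvalue of any $\pi_{0,v}$. This excludes only countably many $t$.

Take $\omega=|\det|^t$. A fixed index would give $\xi_i=|\cdot|^{a_i/2\pm t}$, which we have excluded. So all indices belong to pairs, and $n_0$ is even. On the factor attached to a pair, the determinant on $V_0^+$ is $z\cdot z^{-1}=1$, so $\omega$ is trivial there. Each pair thus contributes a multiple of $[2]$, and (3.4.2.2) follows.

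*Step 2: global divisibility.* Write $\Pi(\pi_0)=\sum[b_i]\tau_i$ as in (3.1.2.1). Modulo $[2]=\nu+\nu^{-1}$, the polynomial $[b]$ is congruent to the integer $\sin(b\pi/2)$. Put
$$R=\sum_i\sin(b_i\pi/2)\,\tau_i-\varepsilon\mathbf 1.$$
By (3.4.2.2), $c_v(R)$ is a multiple of $[2]$ for almost all $v$.

A non-zero multiple of $[2]$ in $\mathbb Z[\mathbb C^\times]$ has two points in its support whose moduli have ratio at least $q_v$. One sees this from the terms of largest and smallest modulus. By (JS2), $c_v(R)$ has no two such points. So $c_v(R)=0$ for almost all $v$, and $R=0$ by (JS1).

*Step 3: positivity and type.* For a self-dual cuspidal $\tau$, let $\mu(\nu)=\sum\mu_j\nu^j$ be the coefficient of $\tau$ in $\sum[b_i]\tau_i-\varepsilon\mathbf 1$. This Laurent polynomial is symmetric, and $\mu_j\geq\mu_{j+2}\geq0$ for $j\geq1$.

Since $R=0$, we can write $\mu=[2]\mu'$ with $\mu'$ a symmetric integral Laurent polynomial. For $j\geq0$,
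$$\mu'_j=\mu_{j+1}-\mu_{j+3}+\mu_{j+5}-\cdots\geq0.$$
So $\Pi(\pi_0)-\varepsilon\mathbf 1=[2]\Pi_0'$, with $\Pi_0'$ effective and self-dual.

Finally, suppose that $\tau$ itself occurs in $\Pi_0'$, that is, $\mu_0'\ne0$. Then $\mu_1\neq0$, so $\tau=\tau_i$ for some $i$ with $b_i$ even. The dual group of $G(V_0)$ is orthogonal, so $\tau$ is symplectic. Hence $\Pi_0'$ is symplectic. □

### 3.5 Proof of Theorem 1.1.4.1

**3.5.1.** If $\widehat G_X=\widehat G$, take $\pi'=\pi$. Otherwise, let $\pi$ be a subquotient of $I_P(\sigma_\lambda)$ with $\lambda\in\Sigma_X(P,\sigma)$. By Theorem 2.2.3.1, $\sigma_\lambda^\vee$ is $x$-distinguished for some admissible $x$.

The conclusion of the theorem is stable under contragredient. So it suffices to study the parameter $\Pi=\Pi(\pi)^\vee$, which is built from $\sigma_\lambda^\vee$ as in §3.1.2. We show that it has the shape prescribed by the table in §1.1.3.

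**3.5.2. Cases (A1) and (A2). —** Proposition 3.3.1.1 gives $\Pi=[2]\Pi'$ in case (A1). In case (A2) it gives $\Pi=\Pi'+[p-q]$, with $\Pi'$ symplectic.

**3.5.3. Case (B). —** Here $d\geq2$, so $\gamma=1$. We claim that $\Pi\geq[d-1]$.

If $d_0\geq1$, then $\Pi(\pi_0)\geq[d_0-1]$. This is trivial for $d_0=1$. For $d_0\ge2$ it is Proposition 3.4.1.1, which applies because $\dim V_0\neq2$. There are now three possibilities.

- If $d_0\geq d$, the claim follows at once.
- If $1\le d_0<d$, Proposition 3.3.1.1 gives
$$\Pi\geq[d_0-1]+\langle d_0\rangle+\langle d_0+2\rangle+\dots+\langle d-2\rangle=[d-1].$$
- If $d_0\le0$, the terms $\langle h\rangle$ with $0\le h\le d-2$ in that proposition already have sum at least $[d-1]$.

Thus $\Pi=\Pi'+[p-q-1]$ with $\Pi'$ effective. Both $\Pi$ and $[p-q-1]$ have the type of $\widehat G$ and trivial determinant, so the same is true of $\Pi'$. Its degree is $2q$ if $p+q$ is odd, and $2q+1$ otherwise.

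**3.5.4. Cases (C) and (D). —** By Proposition 3.4.2.1, $d_0=0$. Adding the conclusions of Propositions 3.3.1.1 and 3.4.2.1 gives, with $\Pi'$ symplectic,
$$\Pi=[2]\Pi'+[2(p-q)+1]\quad\text{in case (C)},\qquad\Pi=[2]\Pi'+\epsilon\langle0\rangle\quad\text{in case (D)}.$$
In case (D), $n_0$ is even, so $\epsilon$ is the parity of $n$. Hence $\epsilon\langle0\rangle=(2n-4m)\mathbf 1$.

**3.5.5. Conclusion. —** In every case, $\Pi'$ is the parameter of an automorphic representation $\pi'$ of $G_X(\mathbb A)$. This is clear in case (A1), and follows from Lemma 3.1.2.2 in the other cases.

At almost all places, the two classes in the theorem then have the same eigenvalues in the standard representation. Hence they are conjugate in $\widehat G$, or in $O(2n,\mathbb C)$ when $G=SO(2n)$. □

### 3.6 Proof of Theorem 1.2.3.1

**3.6.1. Necessity. —** The shape of $\Pi(\pi)$ was found in §3.5.2. Suppose that $d=0$ and that $|\cdot|^{1/2}$ does not occur in $\Pi(\pi)$.

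Then the path in the proof of Proposition 3.3.1.1 has no step. Indeed, its first step would contribute $\nu^{-1}$, and $\Pi(\pi)$ is self-dual. So every $s_i$ is zero.

A self-dual $\tau$ of odd multiplicity cannot come only from pairs, so it occurs at a fixed index. By Lemma 3.2.3.1 and (P3), $L(1/2,\tau)\neq0$.

**3.6.2. Sufficiency. —** Write $\Pi'=\sum\tau_i+\sum(\kappa_j+\kappa_j^\vee)$, with the $\tau_i$ distinct and symplectic. We construct an admissible point. Use a pair of indices for each $\kappa_j+\kappa_j^\vee$, and a fixed index of trace zero for each $\tau_i$. Order the fixed indices as follows.

1. If $d>0$, put the $\tau_i$ first, followed by $d$ upward steps. The steps contribute $[d]$, and each $\tau_i$ has $s_i=d$.
2. If $d=0$ and $|\cdot|^{1/2}$ occurs, one of the pairs is $\nu+\nu^{-1}$. Replace it by an upward step before the $\tau_i$ and a downward step after them. These steps contribute $\nu^{-1}+\nu$, and each $\tau_i$ has $s_i=-2$.
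3. In the remaining case use no steps. Then $s_i=0$.

Each choice defines an involution $J$ of trace $d$, and hence a point $x\in X(F)$. In each case $L(1/2-s_i/2,\tau_i)\ne0$: by (P3) in cases 1 and 2, and by hypothesis in case 3. So by Lemma 3.2.3.1 and (P3), the resulting cuspidal representation of $M(\mathbb A)$ is $x$-distinguished.

The group $M_x$ is a product of general linear groups, so $\ker^1(F,M_x)$ is trivial. Theorem 2.2.3.1(2) therefore applies to the contragredient representation. Its cuspidal support is again $\Pi(\pi)$, since $\Pi(\pi)$ is self-dual. The constituents of an induced representation do not depend on the order of the blocks, so $\pi$ appears in the spectrum of $X$.

**3.6.3. The trace formula. —** Suppose that $\chi$ contains no representation that appears in the spectrum of $X$. Then $K_{\Phi,\chi}=0$ for all $\Phi$, by §2.1.3.

Let $f\in C_c^\infty(G(\mathbb A))$, and let $K_{\chi,f}$ be the $\chi$-component of its automorphic kernel. The function $g\mapsto\int_{[H]}K_{\chi,f}(g,h)\,dh$ is of the form $K_{\Phi,\chi}$, so it vanishes.

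By [CL, théorème 3.3.3.1], the truncated distribution $J^T_\chi(f)$ differs from the truncated $H$-period of this function by an error that tends to $0$ as $T\to\infty$ in a cone. So the exponential polynomial $T\mapsto J_\chi^T(f)$ tends to $0$ in that cone. Its constant term $J_\chi(f)$ therefore vanishes. By continuity, $J_\chi$ vanishes on all Schwartz functions. □
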